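\documentclass{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\bH}{\mathbf H}
\newcommand{\bG}{\mathbf G}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\loc}{loc}

\begin{document}
\title{The Source of Positive $\mu$-invariants in Anticyclotomic $\mathbb Z_p$-extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
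Iwasawa obtained positive $\mu$-invariants by ramifying primes that split completely in the anticyclotomic $\Z_p$-extension of an imaginary quadratic field $k$. We prove a converse for every $p$ and every Galois extension of $k$ whose commutator subgroup is a $p$-group. For all abelian extensions, and for a class of non-abelian ones, we express $\mu$ as a sum of local terms, up to an error bounded in terms of the degree.
\end{abstract}
\maketitle

\section{Introduction}
In a $\Z_p$-extension of a number field, the exponent of $p$ in the class number of the $m$th layer is eventually $\mu p^m+\lambda m+\nu$. Ferrero and Washington \cite{FW} proved that $\mu=0$ for the cyclotomic $\Z_p$-extension of an abelian field. Iwasawa \cite{Iw} extended such vanishing statements to $p$-extensions, and in the same paper he found examples with $\mu>0$. The simplest ones come from the anticyclotomic $\Z_p$-extension $k_\infty$ of an imaginary quadratic field $k$. If $K/k$ is cyclic of degree $p$ and is ramified at $s$ inert primes not dividing $p$, then genus theory gives $\mu\ge s-1$ for $Kk_\infty/K$. See \cite{HM} for generalizations.

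Hubbard and Washington \cite{HW} evaluated $\mu$ in many of these examples. They asked whether the bound is sharp, whether the ramified primes account for all of $\mu$, and, more broadly, what makes $\mu$ positive. Even for $K=k$, the vanishing of $\mu$ for non-split $p$ appears as a conjecture in \cite{KW}.

We treat these questions for the Galois extensions $K/k$ that are $p$-extensions of abelian extensions. This is the analogue of the class of fields covered by the results of Ferrero--Washington and Iwasawa. There is no restriction on $p$, on $k$, or on the ramification of $K/k$.

Theorem \ref{Main} gives a necessary and sufficient condition for $\mu>0$. For a $p$-extension, abelian or not, the condition is that $K/k$ be ramified at two or more primes that split completely in $k_\infty$. Theorem \ref{Ram} shows that the ramified primes of a $p$-extension account for all of $\mu$ exactly when at most one of these primes has a non-cyclic decomposition group. Theorem \ref{Formula} is a formula of Riemann--Hurwitz type for $\mu$, with an error term bounded independently of the ramification. In degree $p$ we find $\mu=\max(s-1,0)$.

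The closest earlier results come from $L$-values. For split $p$, Gillard \cite{Gi} and Schneps \cite{Sc} treated the $\Z_p$-extension ramified at one prime, and Finis \cite{Fi}, Hida \cite{Hi}, and Hsieh \cite{Hs} computed $\mu$-invariants of anticyclotomic Katz $L$-functions. The first vanishing results at inert $p$ are due to Burungale, He, Kobayashi, and Ota \cite{BHKO}, who study self-dual Hecke characters; see also \cite{BHTY}.

Our proof works with elliptic units. It follows the strategy that Vatsal \cite{Va} and Cornut \cite{Cor} introduced for Heegner points: reduce at a supersingular prime and apply theorems of Ratner and Ihara. Reductions of elliptic units at inert primes also appear in \cite{DHRV}. The feature that lets us handle all characters and all $p$ is that we divide a modular unit by as much as possible before evaluating it at CM points. We never need to know how large this divisor is.

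\section{Preliminaries}\label{SectPrelim}

We fix the following notation.
\begin{itemize}
\item $p$ is any prime, $k$ is any imaginary quadratic field, and $k\subset k_1\subset\cdots\subset k_\infty$ is the anticyclotomic $\Z_p$-extension. Its group is $\Gamma$, with topological generator $1+T$.

\item A prime $v$ of $k$ is called \emph{non-split} if $v\nmid p$ and $v=\bar v$. The absolute Galois group of $k_v$ is $G_v$, and $\omega$ is the mod $p$ cyclotomic character.

\item $K/k$ is a finite Galois extension with group $G$. \emph{The commutator subgroup of $G$ is assumed to be a $p$-group.} The decomposition and inertia groups at $v$ are $D_v\supseteq I_v$.

\item $S$ is the set of non-split primes $v$ such that $p$ divides $|I_v|$.

\item $X$ is the inverse limit of the $p$-class groups of the algebras $K\otimes_kk_m$. It is a module over $\Z_p[[\Gamma]][G]$, induced from the unramified Iwasawa module of $K_\infty=Kk_\infty$. Its $\mu$-invariant is that of $K_\infty/K$, and we call it $\mu$.

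\item $\cO$ is the ring of integers of a sufficiently large finite extension $\Phi$ of $\Q_p$, with uniformizer $\varpi$ and residue field $\F$. The \emph{corank} of a discrete $\F[[\Gamma]]$-module is the rank of its dual.

\item $R$ is the localization of $\cO[[\Gamma]]$ at the prime $(\varpi)$. Lengths over $\cO$ and $R$ are normalized by $\len(\cO/p)=\len(R/p)=1$. Thus $\mu=\len(R\otimes X)$.

\item $\widehat k$ and $\A$ are the finite adeles of $k$ and $\Q$. We put $k_\ell=k\otimes\Q_\ell$ and $O_\ell=O_k\otimes\Z_\ell$.
\end{itemize}

\begin{lemma}\label{Split} Let $x\in\widehat k^\times$ have $x_p=1$. Then $x$ has trivial image in $\Gamma$ if and only if its ideal is fixed by complex conjugation. In particular, the non-split primes split completely in $k_\infty$, and all other finite primes are finitely decomposed.
\end{lemma}
\begin{proof} If the ideal is fixed, the image of $x$ equals its inverse, so it is trivial. For the converse, let $J=\A^\times\prod_{v\nmid p}O_v^\times$. The group $O_p^\times/\Z_p^\times$ has $\Z_p$-rank one, and its image in $\widehat k^\times/k^\times J$ has finite index. Hence $\widehat k^\times/k^\times J\to\Gamma$ has finite kernel, and a power of $x$ lies in $\alpha J$ for some $\alpha\in k^\times$. The component at $p$ shows that $\alpha\in\Q$, so the ideal of $x$ is fixed. Finally, the primes above $p$ ramify in $k_\infty$. \end{proof}

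We will consider groups of classes in $H^1(k_\infty,\cdot)$ that are cut out by local conditions. Above a finitely decomposed prime, replacing one finite local condition by another does not affect the corank. We use this without further comment.

Let $\Sigma$ be a finite set of primes of $k$ containing those above $p$. Let $M$ be a finitely generated $\cO$-module with a Galois action unramified outside $\Sigma$. Put
$$
\bH^i(M)=R\otimes\varprojlim_m H^i(G_\Sigma(k_m),M),\qquad
\bH^i_v(M)=R\otimes\varprojlim_m\bigoplus_{v'\mid v}H^i(k_{m,v'},M).
$$
We have $\bH^0=0$, so $\bH^1(M)$ is torsion-free when $M$ is. If $v$ is non-split, then $\bH^i_v(M)=R\otimes_\cO H^i(k_v,M)$. For all other $v$ we have $\bH^2_v(M)=0$. By Poitou--Tate duality, $\bH^2(M)\to\bigoplus_{v\in\Sigma}\bH^2_v(M)$ is surjective. Tate's Euler characteristic formula gives
\begin{equation}\label{EC}
\operatorname{rank}\bH^1(M)-\operatorname{rank}\bH^2(M)=\operatorname{rank}M,
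\end{equation}
and the same formula holds for lengths when $M$ is finite.

\section{A Converse to Iwasawa's Construction}

The arithmetic content of the paper is in the next proposition. It is proved in Sections \ref{SectUnits}--\ref{SectDescent}.

\begin{proposition}\label{Key} Let $\theta:\Gal(\bar k/k)\to\F^\times$ be a character. Let $S_1$ and $S_2$ be disjoint finite sets of non-split primes, with $\theta=1$ on $G_v$ for $v\in S_1$ and $\theta=\omega$ on $G_v$ for $v\in S_2$. For each $v\in S_1$, choose a nonzero $\psi_v\in\Hom(G_v,\F_p)$. Consider the classes in $H^1(k_\infty,\F(\theta))$ that are unramified outside $S_1\cup S_2$ and whose localizations above each $v\in S_1$ lie in $\F\psi_v$. They form a module of corank $\max(|S_2|-1,0)$.
\end{proposition}

\begin{theorem}\label{Main} For a character $\theta:G\to\F^\times$, let $s_\theta$ be the number of $v\in S$ such that $\theta=\omega$ on $G_v$. Then $\Hom_G(X,\F(\theta))$ has corank $\max(s_\theta-1,0)$. Consequently,
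$$
\mu>0\iff s_\theta\ge2\text{ for some }\theta.
$$
In particular, if $G$ is a $p$-group, then $\mu>0$ if and only if at least two non-split primes ramify in $K/k$.
\end{theorem}
\begin{proof} By inflation and restriction, $\Hom_G(X,\F(\theta))$ agrees up to finite groups with the module of classes in $H^1(k_\infty,\F(\theta))$ that become unramified over $K_\infty$. At each prime this is a finite local condition. If $p\nmid|I_v|$, it says that the class is unramified.

If $v\in S$, it is no condition at all, by Abhyankar's lemma. The maximal pro-$p$ quotient of inertia at $v$ is $\Z_p(1)$, so there are ramified classes in $H^1(k_v,\F(\theta))$ exactly when $\theta=\omega$ on $G_v$. Proposition \ref{Key}, with $S_1$ empty, gives the corank.

A normal $p$-subgroup acts trivially on a simple module in characteristic $p$. Hence the simple $R[G]$-modules are the modules $(R/\varpi)(\theta)$, and $R\otimes X$ is nonzero exactly when one of the coranks is positive. If $G$ is a $p$-group, then $Nv\equiv1\pmod p$ for all $v\in S$, so $s_1=|S|$. \end{proof}

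\section{Ramified Primes}

Let $X'$ be the quotient of $X$ by the classes of the primes above $S$.

\begin{theorem}\label{Ram} Suppose that $G$ is also nilpotent. For $\theta:G\to\F^\times$, let $t_\theta$ be the number of $v\in S$ such that $\theta(D_v)=1$ and the $p$-Sylow subgroup of $D_v$ is not cyclic. Then $\Hom_G(X',\F(\theta))$ has corank $\max(t_\theta-1,0)$. In particular, $\mu(X')=0$ if and only if there is at most one $v\in S$ for which the $p$-Sylow subgroup of $D_v$ is not cyclic.
\end{theorem}
\begin{proof} Argue as for Theorem \ref{Main}. The classes must now become locally trivial over $K_\infty$ at the primes above $S$, so the condition at $v\in S$ is $H^1(D_v,\F(\theta))$.

If $\theta(D_v)\ne1$, this group is zero, and so is the unramified subgroup. If $\theta(D_v)=1$, it is $\Hom(D_v,\F)$. This is a line $\F\psi_v$ when the $p$-Sylow subgroup of $D_v$ is cyclic. Otherwise it is all of the two-dimensional space $H^1(k_v,\F)$, and $\omega=1$ on $G_v$. Apply Proposition \ref{Key}, with $S_1$ and $S_2$ the primes of these two kinds. The last assertion follows because $t_\theta\le t_1$. \end{proof}

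\begin{corollary}\label{DegP} Suppose that $K/k$ is cyclic of degree $p$ and that exactly $s$ non-split primes ramify in it. Then $\mu=\max(s-1,0)$, and $p$ annihilates $R\otimes X$.
\end{corollary}
\begin{proof} By Theorem \ref{Ram}, the primes above $S$ generate $R\otimes X$. They are fixed by $G$. Their $p$th powers come from the tower $k_\infty/k$, which has $\mu$-invariant $0$ by Theorem \ref{Main}. So $G$ acts trivially on $R\otimes X$, and $p$ annihilates it. Its length is therefore the corank of $\Hom_G(X,\F)$, which Theorem \ref{Main} evaluates. \end{proof}

\section{A Formula for $\mu$}

For a finite abelian group $D$, let $c(D)$ be the number of its cyclic $p$-subgroups, including the trivial one.

\begin{theorem}\label{Formula} Suppose that, for each $v\in S$, the group $I_v$ is normal in $G$ and $D_v$ is either cyclic or central. (This holds whenever $G$ is abelian.) Then
$$
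\mu=\sum_{v\in S}[G:D_v]\big(c(D_v)-c(D_v/I_v)\big)+\delta,\qquad |\delta|\le |G|\ord_p|G|.
$$
\end{theorem}
\begin{proof} Let $\Sigma$ consist of the primes that divide $p$ or ramify in $K$, and let $\Sigma_0$ be its set of non-split primes. Choose a maximal order $\mathcal M\supseteq\cO[G]$ in $\Phi[G]$. Then $|G|\mathcal M\subseteq\cO[G]$. As a left module, $\mathcal M=\bigoplus_\rho L_\rho^{\dim\rho}$, where $L_\rho$ is a lattice in the irreducible representation $\rho$. We compare $\cT_0=\cO[G](1)$ with $\cT_1=\mathcal M(1)$, using Selmer complexes \cite{Ne}.

Let $\cT$ be one of these lattices or $L_\rho(1)$. Let $C$ and $C_v$ be the cochain complexes that compute $\bH^*(\cT)$ and $\bH_v^*(\cT)$. Let $U_v\subset C_v$ consist of the $0$-cochains and the $1$-cocycles whose classes are torsion. The complex
$$
\operatorname{Cone}\Big(C\to\bigoplus_{v\in\Sigma_0}C_v/U_v\Big)[-1]
$$
has cohomology only in degrees $1$ and $2$. Call these groups $E(\cT)$ and $X(\cT)$. There is an exact sequence
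\begin{multline*}
0\to E(\cT)\to\bH^1(\cT)\to\bigoplus_{v\in\Sigma_0}\bH^1_v(\cT)/\text{torsion}\\
\to X(\cT)\to\bH^2(\cT)\to\bigoplus_{v\in\Sigma_0}\bH^2_v(\cT)\to0.
\end{multline*}
For $\cT_0$, the map out of $\bH^1$ takes $\Sigma$-units to their divisors, and the kernel of the last map is given by the $\Sigma$-class groups. Hence $\len X(\cT_0)=\mu$. By (\ref{EC}), $E(\cT_0)$ has rank $|G|$.

Call a pair $(\rho,v)$ \emph{special} if $v\in S$ and $\rho(I_v)\ne1$. For such a pair, our hypothesis implies that $\rho^{I_v}=0$ and that $\rho(D_v)$ is cyclic. For the other pairs with $v\in\Sigma_0$, the order of $\rho(I_v)$ is prime to $p$.

We claim that $X(\cT_1)=0$. Let $\cA=\Hom(L_\rho,\Q_p/\Z_p)$. By Poitou--Tate duality, it suffices to show that the following group has finite $\varpi$-torsion: the classes in $H^1(G_\Sigma(k_\infty),\cA)$ that are locally divisible above $\Sigma_0$ and locally trivial above the rest of $\Sigma$. Lift a $\varpi$-torsion class to $H^1(k_\infty,\cA[\varpi])$.

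If $(\rho,v)$ is special, then $H^1(k_v,\cA)$ is finite. So the lift vanishes on the kernel of $\rho$ in each decomposition group above $v$. The same is true for $v\in\Sigma\setminus\Sigma_0$. At every other prime, $\cA^{I_v}$ is divisible, so the lift is unramified and vanishes on the kernel of $\rho$ in the inertia group.

Each of these conditions asks for vanishing on a subgroup that acts trivially. Such conditions pass to submodules and quotients of $\cA[\varpi]$. It therefore suffices to prove finiteness with $\cA[\varpi]$ replaced by a composition factor $\F(\theta)$. At a special pair the condition is now $H^1(\rho(D_v),\F(\theta))$. This is either zero, or a line $\F\psi_v$ with $\theta=1$ on $G_v$. Proposition \ref{Key}, with $S_2$ empty, proves the claim.

Let $t_v(\cT)=\len H^0(k_v,\cT\otimes\Q_p/\Z_p)$, which is the length of the torsion of $\bH^1_v(\cT)$. Take Euler characteristics for the map of complexes induced by $\cT_0\subset\cT_1$. The local Euler characteristics of $\cT_1/\cT_0$ vanish, and the global one is given by (\ref{EC}). We obtain
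$$
\mu=\sum_{v\in\Sigma_0}\big(t_v(\cT_1)-t_v(\cT_0)\big)+\len(\cT_1/\cT_0)-\len\big(E(\cT_1)/E(\cT_0)\big).
$$
Each of the last two modules has $|G|$ generators and is killed by $|G|$. This gives the bound on $\delta$.

It remains to evaluate the local terms. If $(\rho,v)$ is not special, then
$$
t_v(L_\rho(1))=\ord_p\det(Nv\cdot\mathrm{Frob}_v-1\mid\rho^{I_v}).
$$
Counted with multiplicity, these add up to $[G:D_v]\ord_p(Nv^{|D_v/I_v|}-1)=t_v(\cT_0)$.

If $(\rho,v)$ is special, the $I_v$-invariants of $L_\rho\otimes\Q_p/\Z_p$ are killed by the $p$-part of $|I_v|$. This divides $Nv-1$ because $D_v$ is abelian, so the Tate twist has no effect. Thus $t_v(L_\rho(1))=\ord_p\det(g-1)$, where $g$ generates $\rho(D_v)$. A character of $D_v$ occurring in $\rho$ contributes $1/(p^j-p^{j-1})$ if its order is $p^j$, and $0$ if its order is not a power of $p$. The characters that occur are those nontrivial on $I_v$, each with total multiplicity $[G:D_v]$. The sum is $[G:D_v](c(D_v)-c(D_v/I_v))$. \end{proof}

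{\bf Remark.} If $D_v$ is cyclic, the local term is $[G:D_v]\ord_p|I_v|$. The proof identifies $\delta$ in terms of a unit index, which we do not evaluate in general.

\section{Modular Units}\label{SectUnits}

We now begin the proof of Proposition \ref{Key}. Let $\chi:\Gal(\bar k/k)\to\cO^\times$ be any character of finite order, and let $\cT=\cO(\chi)(1)$. Fix a finite Galois extension $L_0/\Q$ that contains $k$, $\mu_{p^2}$, and the field cut out by $\chi$.

Call a non-split prime $\fq$ \emph{admissible} if $\chi$ is unramified at $\fq$, the order of $\chi(\mathrm{Frob}_\fq)$ is prime to $p$, and $G_\fq$ acts trivially on $\cT/\varpi$. Any rational prime whose Frobenius in $L_0$ is complex conjugation is admissible. Fix an admissible $\fq$, lying above $q$.

\subsection{Standard facts}
Let $\bG=\mathrm{GL}_\Q(k)\simeq\mathrm{GL}_2$ and $\bG^1=\mathrm{SL}_\Q(k)$. Let $Y$ be the limit of the affine modular curves over $\Q$. It classifies elliptic curves $E$ up to isogeny, with an isomorphism $\alpha$ from $\widehat k$ to the rational adelic Tate module. The group $\bG(\A)$ acts on functions by $(hf)(E,\alpha)=f(E,\alpha h)$, and $\Q^\times$ acts trivially. The field of constants is $\Q^{\rm ab}$, and $\bG^1(\A)$ fixes it.

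Let $x_0\in Y$ be a curve with complex multiplication by $k$, together with a $k$-linear $\alpha$. Shimura's reciprocity law \cite[Ch.~6]{Shim} says that $x_0$ is defined over $k^{\rm ab}$ and that
\begin{equation}\label{Rec}
\sigma_t(f(x_0))=(tf)(x_0)\qquad(t\in\widehat k^\times),
\end{equation}
for the appropriate normalization $t\mapsto\sigma_t$ of the Artin map. We write $\chi(t)=\chi(\sigma_t)$.

Let $\cE$ be the group of units on $Y$, and let $\cU$ be its quotient by the constants. Let $\cE_\Z\subset\cE$ be the unit group of the integral closure of $\Z[j]$. Both $\cU$ and $\cE/\cE_\Z$ are torsion-free. We write unit groups additively after tensoring them with $\cO$ over $\Z$.

The invariants of an open subgroup in $\cU$ are finitely generated. Indeed, open subgroups of $\mathrm{SL}_2(\widehat\Z)$ have finite abelianization. So a fixed power of each invariant class is represented by a unit of fixed level, and is determined by its divisor.

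The Siegel units give a linear map $\phi\mapsto g(\phi)\in\cU\otimes\Phi$, defined on the locally constant, compactly supported functions $\phi:\widehat k\to\Phi$ with $\phi(0)=0$. It is $\bG(\A)$-equivariant, where $(h\phi)(x)=\phi(h^{-1}x)$. See \cite[Ch.~2]{KL} and \cite[\S1]{Col}.

We need two further properties. First, the Siegel unit of a torsion point whose order is not a prime power is a unit over $\Z$. Second, the orders of Siegel units at the cusps are given by the second Bernoulli function. Its Fourier series shows that, for each surjective linear form $\xi:\widehat k\to\A$, there is a cusp where the order of $g(\phi)$ is a nonzero multiple of
\begin{equation}\label{Cusp}
\sum_{r\in\Q^\times}r^{-2}\widehat\phi(r\xi),\qquad \widehat\phi(\xi)=\int_{\widehat k}\phi(x)\,\mathbf e(\xi(x))\,dx.
\end{equation}
Here $\mathbf e$ is the standard character of $\A/\widehat\Z=\Q/\Z$. Our functions will have algebraic values, which we regard as complex numbers in (\ref{Cusp}).

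\subsection{A primitive unit}
Write $O_p=\Z_p\oplus\Z_p\vartheta$ and $O_{p,n}=\Z_p+p^nO_p$. Choose $n_0\ge2$ such that $\chi$ is trivial on $1+p^{n_0}O_p$. Choose a prime $\ell_0\ne p$ that splits completely in $L_0$. Let $V$ be the set of primes $v\nmid pq$ of $k$ that are ramified over $\Q$. Define $\phi$ to be the product of the following local functions.
\begin{itemize}
\item At $p$, take $\phi_{p,n_0}$, where $\phi_{p,n}=\chi\cdot1_{O_{p,n}^\times}$.
\item On $k_{\ell_0}=\Q_{\ell_0}^2$, take $\big(1_{\Z_{\ell_0}}(x)-\ell_01_{\ell_0\Z_{\ell_0}}(x)\big)1_{\Z_{\ell_0}^\times}(y)$.
\item At $v\nmid p\ell_0$, start with $\phi_v=1_{O_v}$ if $\chi$ is unramified at $v$, and with $\phi_v=\chi\cdot1_{O_v^\times}$ otherwise. If $v\in V$, replace $\phi_v$ by $\phi_v+\chi(\pi_v)\pi_v\phi_v$, where $\pi_v$ is a uniformizer.
\end{itemize}
Put
$$
J_\infty=\A^\times\prod_{v\nmid p}O_v^\times\prod_{v\in V}k_v^\times,\qquad J_n=J_\infty O_{p,n}^\times\quad(n\ge n_0).
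$$
Then $t\,g(\phi)=\chi(t)^{-1}g(\phi)$ for $t\in J_{n_0}$. This is clear for units. It follows for $\A^\times=\Q^\times\widehat\Z^\times$, and then for $\pi_v$ with $v\in V$, because $\pi_v^2\in\A^\times O_v^\times$.

\begin{lemma} $g(\phi)\ne0$. \end{lemma}
\begin{proof} The sum (\ref{Cusp}) is twice an absolutely convergent Euler product. The factor at $\ell$ is $\sum_j\widehat\phi_\ell(\ell^j\xi_\ell)\epsilon_\ell^j\ell^{-2j}$, where $\epsilon_\ell$ is a root of unity. We choose $\xi_\ell$ to make this nonzero.

If $\phi_\ell=1_{O_\ell}$, take $\xi_\ell(O_\ell)=\Z_\ell$. The factor is $(1-\epsilon_\ell\ell^{-2})^{-1}$. The same choice works for $1_{O_v}+\chi(\pi_v)1_{\pi_vO_v}$, since the two contributions have absolute values in the ratio $\ell^{\pm1}$.

For the remaining $\ell\ne p$, the support of $\widehat\phi_\ell$ meets each orbit of $\ell^\Z$ at most once, and we take $\xi_\ell$ in the support. This also works at $p$ if $\chi$ is nontrivial on $\Z_p^\times$. If it is trivial there, take $\xi_p(x+y\vartheta)=y$. The factor is then a nonzero geometric series. \end{proof}

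Scale $g(\phi)$ by an element of $\Phi^\times$ to obtain $f_0\in\cU\otimes\cO$ that is not divisible by $\varpi$. This is possible by the finite generation noted above. Let $t_0=(\ell_0,\ell_0^{-1})\in k_{\ell_0}^\times$. Since $t_0$ fixes the constants, $t_0-1$ maps $\cU$ to $\cE$. Define
$$
w=(t_0-1)f_0\in\cE\otimes\cO.
$$
Every $\cO$-linear relation among translates of $g(\phi)$ by elements commuting with $t_0$ holds also for $w$. The torsion points occurring in $g(\phi)$ can be taken to have order divisible by $p\ell_0$. Hence a multiple of $w$, and therefore $w$ itself, lies in $\cE_\Z\otimes\cO$.

Let $\mathcal N\subset\bG^1(\Q_{\ell_0})$ be the group of maps $(x,y)\mapsto(x+cy,y)$. It is normalized by $t_0$. We can average over its compact open subgroups, since $\ell_0\ne p$.

\begin{lemma}\label{Prim} The average of $w$ over a large compact open subgroup of $\mathcal N$ is zero. The image of $w$ in $\cU\otimes\F$ is nonzero.
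\end{lemma}
\begin{proof} The average of $\phi$ over $c\in\Z_{\ell_0}$ is zero, so the same is true of $f_0$. A lift of $f_0$ to $\cE\otimes\cO$ therefore has the same constant average over all large subgroups. This proves the first statement.

If the second were false, $f_0\bmod\varpi$ would be fixed by $t_0$ and by an open subgroup of $\mathcal N$, hence by all of $\mathcal N$. It would then equal its average, which is zero. \end{proof}

\subsection{Its values}
For $n\ge n_0$, let $h_n\in\bG(\Q_p)$ fix $1$ and multiply $\vartheta$ by $p^{n-n_0}$. Then $h_n\phi_{p,n_0}=\phi_{p,n}$. Let $H_n$ be the class field of $k^\times J_n$, and let $F_n$ be its compositum with the field of $\chi$. We have
\begin{equation}\label{Global}
k^\times\cap J_nk_\fq^\times=\Q^\times.
\end{equation}
Indeed, if $\alpha$ lies in the intersection, then $\alpha/\bar\alpha$ is a root of unity congruent to $1$ modulo $p^2$. Thus the relative degrees below can be computed in the idele group.

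The group $J_n/J_\infty\simeq\Z_p$ injects into $\Gamma$. Write $H_n\cap k_\infty=k_m$. Then $n-m$ is constant, and $\Gal(H_n/k_m)=W/k^\times J_\infty$, where $W$ is the kernel of $\widehat k^\times\to\Gamma$.

By (\ref{Rec}), the value $\varepsilon_n=(h_nw)(x_0)$ lies in $O_{F_n}^\times\otimes\cO$, and $\Gal(F_n/H_n)$ acts on it through $\chi^{-1}$. Since $H^0(F_n,\cT)=0$, its Kummer class descends uniquely to $y_n\in H^1(H_n,\cT)$. The identity
$$
\phi_{p,n}=\sum_{t\in O_{p,n}^\times/O_{p,n+1}^\times}\chi(t)\,t\phi_{p,n+1}
$$
shows that $y_{n+1}$ corestricts to $y_n$. Let $z_m\in H^1(k_m,\cT)$ be the corestriction of $y_n$, and let $\bar z_m$ be its image in $H^1(k_m,\cT/\varpi)$. These classes are compatible under corestriction. They are unramified away from $p$ and the conductor of $\chi$.

\section{Supersingular Points}

Write $\loc_\fq$ for localization at all the primes above $\fq$. This section proves the following.

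\begin{proposition}\label{Nonzero} For all large $m$, we have $\loc_\fq\bar z_m\ne0$.
\end{proposition}

Fix a prime $\mathfrak Q$ of $\bar\Q$ above $\fq$, and let $\A^q$ denote the finite adeles away from $q$. The unit $w$ is fixed by $\mathrm{GL}(O_q)$, so it has level prime to $q$. At such levels, $x_0$ reduces modulo $\mathfrak Q$ to a supersingular point $\bar x_0$.

Its endomorphism algebra $B\supset k$ is the quaternion algebra ramified at $q$ and $\infty$, and $\alpha$ identifies $(B\otimes\A^q)^\times$ with $\bG(\A^q)$. Let $B^1$ be the group of elements of norm one. It fixes $\bar x_0$. Every supersingular point has the form $\bar x_0h$ with $h\in\bG(\A^q)$. Since all positive rational numbers are norms from $B$, those on the geometric component of $\bar x_0$ have this form with $h\in\bG^1(\A^q)$.

Let $\langle q\rangle\in\Q_q^\times$ be $q$ or $q^{-1}$, chosen so that $\sigma_{\langle q\rangle}$ induces $x\mapsto x^{q^2}$ on residue fields. By (\ref{Rec}), $\langle q\rangle$ acts on supersingular points as the $q^2$-Frobenius. Admissibility says that $\chi(\langle q\rangle)^{-1}\equiv q^2\pmod\varpi$ and that the order $a$ of $\chi(\langle q\rangle)$ is prime to $p$. The field $\mathbf k=\F_{q^{2a}}$ contains $\mu_p$. Since $\langle q\rangle^a$ fixes $w$, we can define
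$$
r(h)=w(\bar x_0h)\in\mathbf k^\times\otimes\F\qquad(h\in\bG(\A^q)).
$$
This function is invariant under $B^1$ on the left and under an open subgroup on the right.

\begin{lemma}\label{NonConst} For every $h\in\bG(\Q_p)$, the function $r$ is non-constant on $\bG^1(\Q_p)h$.
\end{lemma}
\begin{proof} Suppose it is constant. By strong approximation, $B^1\bG^1(\Q_p)$ is dense in $\bG^1(\A^q)$, so $r$ is constant on $\bG^1(\A^q)h$. The first part of Lemma \ref{Prim} shows that the constant is zero.

Write $hw\equiv\sum w_i\otimes e_i\pmod\varpi$. Here the $e_i$ form a basis of $\F$ over $\F_p$, and the $w_i\in\cE_\Z$ are fixed by $\langle q\rangle^a$ and have level $N\ge3$ prime to $q$. After replacing $N$ by $pN$, their orders at the cusps are divisible by $p$.

Let $\mathcal X$ be the geometric component through $\bar x_0$ of the complete curve of level $N$ in characteristic $q$. The composite of the $q^2$-Frobenius with $\langle q\rangle^{-1}$ defines a model of $\mathcal X$ over $\F_{q^2}$ on which all supersingular points are rational. Ihara \cite{Ih} proved that \emph{this model has no nontrivial connected \'etale cover in which all supersingular points split completely}.

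The $w_i$ lie in $\mathbf k(\mathcal X)$. The Frobenius of $\mathbf k/\F_{q^2}$ acts on them as $\langle q\rangle$, so it multiplies $hw\bmod\varpi$ by $q^2$. It acts in the same way on $\mu_p$. After we choose a generator of $\mu_p$, the Kummer class of $hw$ therefore becomes a Galois-invariant element of $H^1(\mathcal X_{\mathbf k},\F)$.

Because $p\nmid a$, this class descends to $H^1(\mathcal X,\F)$, and the descended class is trivial at every supersingular point. By Ihara's theorem it is zero. Hence each $w_i$ is a $p$th power on $\mathcal X_{\mathbf k}$.

In characteristic zero, $\frac1p\operatorname{div}(w_i)$ is thus a $p$-torsion point of the Jacobian with trivial reduction. Since $p\ne q$, it is trivial. So $w_i$ is a constant times a $p$th power in $\cE$. This contradicts the second part of Lemma \ref{Prim}. \end{proof}

We also need the following consequence of Ratner's orbit closure theorem \cite{Ra}. See \cite[\S2]{CV} or \cite{Shah}.

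\begin{proposition}\label{Ratner} Let $\Gamma_1,\dots,\Gamma_d$ be cocompact lattices in $\mathrm{SL}_2(\Q_p)$, and let $U\simeq\Q_p$ be a maximal unipotent subgroup. Suppose that $\Gamma_i$ is not commensurable with $u^{-1}\Gamma_ju$ for any $i\ne j$ and $u\in U$. Then the diagonal image of $U$ is dense in $\prod_i\Gamma_i\backslash\mathrm{SL}_2(\Q_p)$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{Nonzero}] If the proposition fails, then compatibility under corestriction gives $\loc_\fq\bar z_m=0$ for all $m$. Let $\Delta$ be a set of representatives for $W/k^\times J_\infty k_\fq^\times$ that contains $1$. We take them to have trivial component at $q$.

By (\ref{Global}), the residue field of $H_n$ at $\mathfrak Q$ is $\F_{q^2}$, whether $q$ is inert or ramified in $k$. That of $F_n$ is $\mathbf k$. On unramified classes with coefficients in the trivial module $\cT/\varpi$, corestriction from $H_{n,\mathfrak Q}$ to $k_\fq$ is bijective, and restriction to $F_{n,\mathfrak Q}$ is injective. So the vanishing of $\sigma_t\bar z_m$ at $\mathfrak Q$ says that
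\begin{equation}\label{Vanish}
\sum_{\tau\in\Delta}\chi(\tau)\,r(\tau th_n)=0\qquad(t\in k_p^\times,\ n\ge n_0).
\end{equation}

Let $\iota\in\bG(\Q_p)$ exchange $1$ and $\vartheta$. Let $u(s)$ fix $1$ and send $\vartheta$ to $s+\vartheta$, and let $U=\{u(s):s\in\Q_p\}$. Suppose that $\ord_ps=-j<0$. The function $u(s)\iota\phi_{p,n_0}$ is supported on the elements $y(s+\vartheta+b)$ with $y\in\Z_p^\times$ and $b\in p^{n_0}\Z_p$, where its value is $\chi(y)$. We have $(s+\vartheta)^{-1}=c_1+c_2\vartheta$ with $\ord_pc_1=j$ and $\ord_pc_2=2j$. It follows that
$$
u(s)\iota\phi_{p,n_0}=(s+\vartheta)\phi_{p,n_0+2j},
$$
where $s+\vartheta$ acts as an element of $k_p^\times$. Put $r_\tau(g)=r(\tau tg\iota)$ for $g\in\bG^1(\Q_p)$. Then (\ref{Vanish}) gives
\begin{equation}\label{Vanish2}
\sum_{\tau\in\Delta}\chi(\tau)\,r_\tau(u(s))=0\qquad(s\notin\Z_p).
\end{equation}

The function $r_\tau$ is left invariant under $\Gamma_\tau=(\tau_pt)^{-1}\Gamma'_\tau(\tau_pt)$, where $\Gamma'_\tau\subset B^1$ is a $p$-arithmetic congruence subgroup. The $\Gamma_\tau'$ are commensurable cocompact lattices in $\bG^1(\Q_p)$, and their commensurator in $\bG(\Q_p)$ is $\Q_p^\times B^\times$. Thus $\Gamma_\tau$ is commensurable with $u^{-1}\Gamma_{\tau'}u$ only if
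$$
\tau'_p\,tut^{-1}\,\tau_p^{-1}\in\Q_p^\times B^\times.
$$
If $u=1$, this forces $\tau_p'/\tau_p\in\Q_p^\times k^\times$. Lemma \ref{Split} then gives $\tau'/\tau\in k^\times J_\infty k_\fq^\times$, so $\tau=\tau'$. If $u\ne1$, it forces $\Q_pt$ to be the unique eigenline of an element of the countable set $\tau_p'^{-1}B^\times\tau_p$. Choose $t\in k_p^\times$ outside these countably many lines.

By Proposition \ref{Ratner}, $U$ is dense in $\prod_\tau\Gamma_\tau\backslash\bG^1(\Q_p)$. It remains dense after we remove $u(\Z_p)$, whose image is nowhere dense. Hence (\ref{Vanish2}) implies that $\sum\chi(\tau)r_\tau(g_\tau)=0$ for all tuples $(g_\tau)$. So $r_1$ is constant, contrary to Lemma \ref{NonConst} with $h=t\iota$. \end{proof}

\section{Descent}\label{SectDescent}

Let $\cA=\Hom(\cT,\mu_{p^\infty})\simeq(\Phi/\cO)(\chi^{-1})$. Let $\Sigma$ be a finite set containing the primes above $p$ and those where $\chi$ ramifies.

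\begin{theorem}\label{Sha} The group of classes in $H^1(G_\Sigma(k_\infty),\cA)$ that are locally trivial above $\Sigma$ has finite $\varpi$-torsion. Equivalently, $\bH^2(\cT)\simeq\bigoplus_{v\in\Sigma}\bH^2_v(\cT)$.
\end{theorem}

The equivalence is Poitou--Tate duality. The proof uses the first step of the method of Thaine and Kolyvagin (see \cite{Ru}). Call a prime $\ell\nmid pq\ell_0$ \emph{auxiliary} if it is unramified in $L_0$ and its Frobenius there is complex conjugation. Then $\ell$ is inert in $k$, we have $p^2\mid\ell+1$, and $\ell O_k$ splits completely in every $F_n$. Let $\gamma_0$ be the image of $t_0$ in $\Gamma$. It is nontrivial by Lemma \ref{Split}.

\begin{lemma}\label{Deriv} Let $\ell$ be auxiliary. There is a class $d\in H^1(k_m,\cT/p^2)$, unramified outside $\Sigma$ and $\ell$, such that
$$
\ord_\ell(d)=(\gamma_0-1)\log_\ell(z_m)\quad\text{in }(\cO/p^2)[\Gal(k_m/k)].
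$$
Here $\ord_\ell$ records the valuations at the primes above $\ell$, and $\log_\ell$ records the images of the residues under a surjection $(O_k/\ell)^\times\to\Z/p^2$.
\end{lemma}
\begin{proof} Let $O'=\Z_\ell+\ell O_\ell$, and choose $h\in\bG(\Q_\ell)$ with $hO_\ell=O'$. Define $F_n'$ in the same way as $F_n$, with $O_\ell^\times$ replaced by $O'^\times$. By (\ref{Global}), $F_n'/F_n$ is cyclic of degree $\ell+1$. It is totally ramified above $\ell$ and unramified outside $p\ell$. Let $\sigma$ generate its Galois group.

The unit $\varepsilon'=(hh_nw)(x_0)$ is defined over $F_n'$. The $\ell+1$ translates of $1_{O'}$ under $O_\ell^\times$ add up to $1_{O_\ell}+\ell\,1_{\ell O_\ell}$, so $\varepsilon'$ has norm $(\ell+1)\varepsilon_n$. By Hilbert's Theorem 90,
$$
\varepsilon'-\varepsilon_n=(\sigma-1)\beta,\qquad\beta\in F_n'^\times\otimes\cO.
$$
Let $\kappa$ be the norm of $\beta$, taken in $F_n^\times\otimes\cO/p^2$. It does not depend on the choice of $\beta$, so $\Gal(F_n/H_n)$ acts on it through $\chi^{-1}$. The divisor of $\beta$ is fixed by $\sigma$, so the valuations of $\kappa$ vanish away from $p\ell$.

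The curves $x_0h$ and $x_0$ are joined by an $\ell$-isogeny that respects the level structure away from $\ell$. Their reductions above $\ell$ are supersingular, so this isogeny reduces to Frobenius. The residue fields are $\F_{\ell^2}$, and hence $\varepsilon'-\varepsilon_n\equiv(\ell-1)\varepsilon_n$ at each prime $\mathfrak L$ of $F_n'$ above $\ell$.

On the other hand, $x^{\sigma-1}\equiv\zeta^{\ord_{\mathfrak L}x}\pmod{\mathfrak L}$ for all $x\in F_n'^\times$, where $\zeta\in(O_k/\ell)^\times$ has order $\ell+1$. Since $F_n'/k$ is abelian, $\zeta$ does not depend on $\mathfrak L$. Define $\log$ by $x^{\ell-1}=\zeta^{\log x}$. We conclude that the valuation of $\kappa$ at each prime above $\ell$ is the $\log$ of the residue of $\varepsilon_n$.

The obstruction to descending $\kappa$ to $H^1(H_n,\cT/p^2)$ lies in
$$H^2\big(\Gal(F_n/H_n),H^0(F_n,\cT/p^2)\big).$$
The element $\sigma_{t_0}$ acts trivially on $\cT$, and hence on this group. So $(\sigma_{t_0}-1)\kappa$ descends. Its corestriction to $k_m$ is the required class. \end{proof}

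\begin{lemma}\label{Cheb} There is an integer $b$, independent of $m$, with the following property. Let $c_1\in H^1(k_m,\cT/\varpi)$ and $c_2\in H^1(k_m,\cA[\varpi])$ satisfy $T^bc_i\ne0$. Then there are infinitely many auxiliary primes $\ell$ with $\loc_\ell c_1\ne0$ and $\loc_\ell c_2\ne0$.
\end{lemma}
\begin{proof} Let $L=L_0k_m$, let $\gamma$ generate $\Gal(L_0k_\infty/L_0)\subseteq\Gamma$, and let $\tau$ be complex conjugation. The kernel of restriction to $L$ has bounded dimension. For a suitable $b$, therefore, $c_i$ restricts to a homomorphism on $\Gal(\bar L/L)$ that is not fixed by $\gamma^2$.

Put $c^\tau(g)=c(\tau g\tau)$, so that $c((\tau g)^2)=(c+c^\tau)(g)$. Since $(\gamma c)^\tau=\gamma^{-1}c^\tau$, the homomorphism $c+c^\tau$ cannot vanish for both $c=c_i$ and $c=\gamma c_i$. Let $c_i'$ be a choice for which it is nonzero. A group is not the union of two proper subgroups, so some $g$ has $c_i'((\tau g)^2)\ne0$ for both $i$. By Chebotarev's theorem, we may take $\ell$ with Frobenius $\tau g$ in a large enough finite extension. \end{proof}

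\begin{proof}[Proof of Theorem \ref{Sha}] We have $\F[\Gal(k_m/k)]=\F[T]/(T^{p^m})$. By Proposition \ref{Nonzero}, the classes $\loc_\fq\bar z_m$ define a nonzero element of $\F[[T]]$. So there is a $b_1$ with $T^{p^m-b_1}\bar z_m\ne0$ for large $m$. Let $b_0$ be the $T$-adic order of $\gamma_0-1$ in $\F[[T]]$, and put $e=b+b_0+b_1$.

A $\varpi$-torsion class as in the theorem comes from some $c\in H^1(G_\Sigma(k_m),\cA[\varpi])$, with $m$ large, whose image in the cohomology of $\cA$ is locally trivial above $\Sigma$. Because $\chi$ has finite order, each local group $H^0(\cA)$ either equals $\cA$ or is killed by $p$. Hence $c$ is already locally trivial above $\Sigma$ in the cohomology of $\cA[p^2]$.

Suppose that $T^{e+b}c\ne0$. Apply Lemma \ref{Cheb} to $T^{p^m-b_1-b}\bar z_m$ and $T^ec$ to obtain $\ell\notin\Sigma$. By Lemma \ref{Deriv}, the ideal generated by $\ord_\ell(d)\bmod\varpi$ contains $T^e$.

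Now pair $c$ with the conjugates of $d$ and use global reciprocity. All terms away from $\ell$ vanish. Above $\ell$, the unramified classes pair perfectly with the valuations. Therefore $T^e\loc_\ell c=0$, contrary to the choice of $\ell$.

So $T^{e+b}$ annihilates the module in question. It is cofinitely generated over $\F[[T]]$, hence finite. \end{proof}

\begin{proof}[Proof of Proposition \ref{Key}] Identify $\F_p$ with $\mu_p\subset\cO^\times$. There is a character $\psi:\Gal(\bar k/k)\to\mu_p$ that equals $\psi_v$ at each $v\in S_1$, is trivial at $S_2$, and is unramified at the other non-split primes. Indeed, by Poitou--Tate duality, the obstructions come from elements of $k^\times/k^{\times p}$ that are locally trivial at all split primes. These primes have density one, so there is no obstruction.

Let $\chi^{-1}$ be the product of $\psi$ and the Teichm\"uller lift of $\theta$. Then $\cA[\varpi]=\F(\theta)$, and every prime of $S_2$ is admissible. Let $\Sigma$ consist of $S_1$, the primes above $p$, and the primes where $\chi$ ramifies.

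For $v\in S_1$, the kernel of $H^1(k_v,\cA[\varpi])\to H^1(k_v,\cA)$ is $\F\psi_v$. At the other non-split primes of $\Sigma$, the character $\theta$ is ramified and $H^1(k_v,\F(\theta))=0$. So we must find the corank of the module $\mathcal S$ of classes that are unramified outside $\Sigma\cup S_2$ and become locally trivial above $\Sigma$ in the cohomology of $\cA$.

By Theorem \ref{Sha}, the classes in $\mathcal S$ that are unramified above $S_2$ form a finite group. Poitou--Tate duality then shows that the corank of $\mathcal S$ is the dimension over $R/\varpi$ of the cokernel of
$$
\operatorname{Ker}\Big(\bH^1(\cT/\varpi)\to\bigoplus_{v\in\Sigma}\bH^2_v(\cT)\Big)\longrightarrow\bigoplus_{v\in S_2}R\otimes_\cO H^1_{\rm ur}(k_v,\cT/\varpi).
$$
The target has dimension $|S_2|$. By Theorem \ref{Sha} again, the source is $\bH^1(\cT)/\varpi$.

Since $\chi$ is nontrivial on $G_v$ for each non-split $v\in\Sigma$, the module $\bH^2(\cT)$ is torsion. By (\ref{EC}), $\bH^1(\cT)$ is free of rank one. If $S_2$ is not empty, Proposition \ref{Nonzero}, applied with $\fq\in S_2$, shows that the map is nonzero. The cokernel therefore has dimension $\max(|S_2|-1,0)$. \end{proof}

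\section{Examples}

\noindent
$\mathbf{K=k:}$ The set $S$ is empty, so $\mu=0$ for every $k$ and $p$, as predicted in \cite{KW}. The same holds for every $p$-extension of an abelian extension, Galois over $k$, in which at most one non-split prime ramifies.

\medskip
\noindent
{\bf Degree $p$:} Corollary \ref{DegP} determines $\mu$ for all the fields in \cite{HW}. For $p=2$ and $K=\Q(i,\sqrt d)$, the first layers suggested $\mu=3$ for $d=3\cdot7\cdot19$ and $\mu>0$ for $d=47$. The true values are $2$ and $0$. For $p=3$ and $K=\Q(\zeta_3,\sqrt[3]d)$, we get $\mu=2$ for $d=5\cdot11\cdot173$ and for $d=17\cdot53\cdot71$.

\medskip
\noindent
{\bf Pure extensions:} Let $p$ be odd, let $d$ be a product of $s$ distinct inert primes different from $p$, and let $K=k(\zeta_p,\sqrt[p]d)$. This is non-abelian over $k$ when $s\ge1$ and $\zeta_p\notin k$. We have $s_\omega=s$, so $\mu>0$ if and only if $s\ge2$.

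\medskip
\noindent
{\bf A biquadratic family:} Let $p=2$, $k=\Q(i)$, and $K=k(\sqrt d,\sqrt{1+2i})$, where $d$ is a product of $s\ge2$ distinct primes congruent to $3$ or $7$ modulo $20$. The element $1+2i$ is a non-square modulo each of them, so $D_v=G$ and $|I_v|=2$ for all $v\in S$. Theorem \ref{Formula} gives $|\mu-2s|\le8$, and Theorem \ref{Ram} gives $\mu(X')\ge s-1$. Here the ramified primes do not account for all of $\mu$.

\medskip
{\bf Remark.} The hypothesis on $G$ is needed because elliptic units see only one-dimensional representations. The method does not decide whether $\mu>0$ for an arbitrary $G$, and it says nothing about the cyclotomic $\Z_p$-extension.

\begin{thebibliography}{99}
\bibitem{BHKO} A. Burungale, W. He, S. Kobayashi, and K. Ota, Hecke $L$-values, definite Shimura sets and mod $\ell$ non-vanishing, arXiv:2408.13932.
\bibitem{BHTY} A. Burungale, W. He, Y. Tian, and X. Ye, Mod $\ell$ non-vanishing of self-dual Hecke $L$-values over CM fields and applications, arXiv:2508.19706.
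\bibitem{Col} P. Colmez, La conjecture de Birch et Swinnerton-Dyer $p$-adique, Ast\'erisque 294 (2004).
\bibitem{Cor} C. Cornut, Mazur's conjecture on higher Heegner points, Invent. Math. 148 (2002).
\bibitem{CV} C. Cornut and V. Vatsal, CM points and quaternion algebras, Doc. Math. 10 (2005), 263--309.
\bibitem{DHRV} H. Darmon, M. Harris, V. Rotger, and A. Venkatesh, The derived Hecke algebra for dihedral weight one forms, Michigan Math. J. 72 (2022).
\bibitem{FW} B. Ferrero and L. Washington, The Iwasawa invariant $\mu_p$ vanishes for abelian number fields, Ann. of Math. 109 (1979).
\bibitem{Fi} T. Finis, The $\mu$-invariant of anticyclotomic $L$-functions of imaginary quadratic fields, J. Reine Angew. Math. 596 (2006), 131--152.
\bibitem{Gi} R. Gillard, Fonctions $L$ $p$-adiques des corps quadratiques imaginaires et de leurs extensions ab\'eliennes, J. Reine Angew. Math. 358 (1985).
\bibitem{HM} F. Hajir and C. Maire, Prime decomposition and the Iwasawa $\mu$-invariant, arXiv:1601.04195.
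\bibitem{Hi} H. Hida, The Iwasawa $\mu$-invariant of $p$-adic Hecke $L$-functions, Ann. of Math. 172 (2010), 41--137.
\bibitem{Hs} M.-L. Hsieh, On the $\mu$-invariant of anticyclotomic $p$-adic $L$-functions for CM fields, J. Reine Angew. Math. 688 (2014).
\bibitem{HW} D. Hubbard and L. Washington, Iwasawa invariants of some non-cyclotomic $\Z_p$-extensions, J. Number Theory 188 (2018).
\bibitem{Ih} Y. Ihara, On modular curves over finite fields, in \emph{Discrete Subgroups of Lie Groups and Applications to Moduli}, Oxford Univ. Press, 1975, 161--202.
\bibitem{Iw} K. Iwasawa, On the $\mu$-invariants of $\Z_\ell$-extensions, in \emph{Number Theory, Algebraic Geometry and Commutative Algebra}, Kinokuniya, 1973, 1--11.
\bibitem{KL} D. Kubert and S. Lang, \emph{Modular Units}, Springer, 1981.
\bibitem{KW} D. Kundu and L. Washington, Heuristics for anti-cyclotomic $\Z_p$-extensions, arXiv:2207.13199.
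\bibitem{Ne} J. Nekov\'a\v r, \emph{Selmer Complexes}, Ast\'erisque 310 (2006).
\bibitem{Ra} M. Ratner, Raghunathan's conjectures for Cartesian products of real and $p$-adic Lie groups, Duke Math. J. 77 (1995).
\bibitem{Ru} K. Rubin, \emph{Euler Systems}, Princeton Univ. Press, 2000.
\bibitem{Sc} L. Schneps, On the $\mu$-invariant of $p$-adic $L$-functions attached to elliptic curves with complex multiplication, J. Number Theory 25 (1987).
\bibitem{Shah} N. Shah, Unipotent flows on products of $\mathrm{SL}(2,K)/\Gamma$'s, S\'eminaires et Congr\`es, Soc. Math. France, 2009.
\bibitem{Shim} G. Shimura, \emph{Introduction to the Arithmetic Theory of Automorphic Functions}, Princeton Univ. Press, 1971.
\bibitem{Va} V. Vatsal, Uniform distribution of Heegner points, Invent. Math. 148 (2002); Special values of anticyclotomic $L$-functions, Duke Math. J. 116 (2003).
\end{thebibliography}
\end{document}
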